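\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\eu}{eu}
\newcommand{\ep}{\epsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Ymu}{Y_\mu(\widehat{\mathfrak{sl}}(n))}
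\allowdisplaybreaks

\begin{document}
\title{The shifted affine Yangian and non-rectangular $W$-algebras of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f\in\mathfrak{gl}(N)$ be a nilpotent element with $n\geq2$ Jordan blocks. At every level $k$, we construct a homomorphism from a shifted affine Yangian of $\widehat{\mathfrak{sl}}(n)$ to the completed tensor product of the universal enveloping algebra of $\W^k(\mathfrak{gl}(N),f)$ with a Weyl algebra. Its image is dense exactly when $k\neq n-N$. The Weyl algebra is trivial for rectangular $f$, and otherwise cannot be removed without changing the highest weights. This is an affine analogue of the Brundan--Kleshchev theorem. As applications, we prove the Kanno--Tachikawa conjecture on the localized cohomology of affine Laumon spaces, and the AGT identity for pure gauge theory with an arbitrary surface operator.
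\end{abstract}
\textbf{keyword}: shifted Yangian, $W$-algebra, affine Laumon space, AGT conjecture

\section{Introduction}

Guay's affine Yangian $Y_{\hbar,\varepsilon}(\widehat{\mathfrak{sl}}(n))$ \cite{G} is a quantum group generated by currents $X_i^\pm(u)$ and $H_i(u)$, where $i\in\Z/n\Z$. If we let $H_i(u)$ begin with $u^{\mu_i}$ instead of $1$, we obtain the shifted affine Yangian $\Ymu$ (see \cite{FT}). In finite type, Brundan and Kleshchev \cite{BK2} proved that every finite $W$-algebra of type $A$ is a quotient of a shifted Yangian. This article gives an affine version of their theorem.

Let us fix a composition
\[
N=r_1+\cdots+r_n,\qquad r_i\geq1,\quad n\geq2,
\]
and put $r_{i+n}=r_i$. Let $f\in\mathfrak{gl}(N)$ be nilpotent with Jordan blocks of sizes $r_1,\dots,r_n$, and let $\W=\W^k(\mathfrak{gl}(N),f)$.

For $f=0$, the affine Yangian maps to the universal enveloping algebra $\mathcal U(\W)$ by the evaluation map \cite{G,K}. When all $r_i$ are equal, a homomorphism with dense image was given by Ueda \cite{U1} and Kodera--Ueda \cite{KU}. For general $f$, Ueda \cite{U2,U} constructed a homomorphism
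\[
Y_{\hbar,\varepsilon}(\widehat{\mathfrak{sl}}(q_{Min}))\to\mathcal U(\W),
\]
where $q_{Min}\geq3$ is the number of Jordan blocks of the largest size. Blocks of the other sizes are treated in \cite{U3}. In these results the Yangian is unshifted and is attached to blocks of a single size. The problem of passing to a shifted affine Yangian which involves all the blocks is raised in \cite{U,U4}, following Creutzig--Diaconescu--Ma \cite{CDM}.

To solve it we must enlarge the target. Let $\F$ be the polynomial ring with $\max(r_i-r_j,0)$ generators of degree $j-i$ for each $1\leq i\leq n$ and $j>i$. Let $\mathcal D$ be the Weyl algebra of differential operators on $\F$. Thus $\mathcal D=\C$ exactly when $f$ is rectangular. We grade $\mathcal U(\W)$ by the principal degree attached to the composition (Sections 3 and 5), and take all degreewise completions with respect to this degree.

The Verma modules $\M_\alpha$ of $\W$ are labelled by $\alpha\in\C^N$. They depend only on the polynomials $p_i(u)=\prod_c(u-\alpha_c)$, $i\in\Z/n\Z$, where $c$ runs over the $i$-th block (Section 6). Throughout the article we set
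\begin{equation}\label{param}
\mu_i=r_{i+1}-r_i,\qquad \ep_1=1,\qquad \ep_2=-\frac{k+N}{n},\qquad \ep_3=\frac{k+N-n}{n}.
\end{equation}

\begin{Theorem}\label{A}
Let $k\in\C$.
\begin{enumerate}
\item There is a degree-preserving homomorphism
\[
\Phi\colon \Ymu\to\mathcal U(\W)\widehat\otimes\mathcal D
\]
such that $H_i(u)$ acts on the highest weight vector of $\M_\alpha\otimes\F$ by $p_{i+1}(u-\ep_3)/p_i(u)$.
\item The image of $\Phi$ is dense if and only if $k\neq n-N$.
\item If $k\notin\mathbb Q$, the kernel of $\Phi$ is the common annihilator of the modules in Theorem~\ref{B}.
\item If $f$ is not rectangular, no degree-preserving homomorphism $\Ymu\to\mathcal U(\W)$ gives the modules $\M_\alpha$ the highest weights in {\rm(1)}.
\end{enumerate}
\end{Theorem}

The motivation for this problem is the AGT conjecture with a surface operator \cite{BFFR,Wy,KT}. The instanton moduli space in that setting is the affine Laumon space of type $(r_1,\dots,r_n)$. Its torus fixed points are the $N$-tuples $\lambda$ of Young diagrams. Kanno and Tachikawa \cite[(3.11)]{KT} conjectured that its equivariant cohomology is the tensor product of a Verma module of $\W$ and a Fock space. We call $(k,\alpha)$ \emph{generic} if $k\notin\mathbb Q$ and $\alpha_c-\alpha_{c'}\notin\Z\ep_1+\Z\ep_2$ for $c\neq c'$.

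\begin{Theorem}\label{B}
For generic $(k,\alpha)$, the $\Ymu$-module $\M_\alpha\otimes\F$ is irreducible. It has a basis indexed by the fixed points $\lambda$, in which the action is given by \eqref{matrix}. This identifies it with the localized equivariant cohomology of the affine Laumon space. Its contravariant form is the intersection form, up to a sign on each component.
\end{Theorem}

The components of the affine Laumon space are indexed by $\beta\in\Z_{\geq0}^n$. We write $\lambda\vdash\beta$ if $\lambda$ lies in the component $\beta$, and $\eu(T_\lambda)$ for the product of the tangent weights at $\lambda$. Coherent vectors, also called Whittaker vectors of $\W$, are recalled in Section 9.

\begin{Theorem}\label{Cth}
For generic $(k,\alpha)$, the module $\M_\alpha$ has a unique coherent vector $\mathsf w=\sum_\beta\mathsf w_\beta$ and a unique coherent covector $\mathsf w^*$. Their pairing is the instanton partition function:
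\[
\mathsf w^*(\mathsf w_\beta)=(-1)^{\sum_ir_i\beta_i}\sum_{\lambda\vdash\beta}\frac1{\eu(T_\lambda)}.
\]
\end{Theorem}

For $f=0$, results of this kind are due to Braverman \cite{Br} and Feigin--Finkelberg--Negu\c t--Rybnikov \cite{FFNR}. The case $n=1$, which we exclude, is the original AGT relation, proved in \cite{SV,MO}. The finite analogue is proved in \cite{BFFR}. The shifted affine Yangian was already known to act on the cohomology \cite[Section 12]{FT}; the new point in Theorem~\ref{B} is the identification with $\M_\alpha\otimes\F$. Negu\c t studied $q$-deformed versions in \cite{N1} and, for rectangular $f$, in \cite{N2}.

The proof does not use the coproduct. We let the Yangian act on Whittaker vectors in $\widehat{\mathfrak{gl}}(N)$-modules, and then compare these vectors with the Drinfeld--Sokolov reduction. The currents come from corner entries of a resolvent, as does the Lax operator of De Sole--Kac--Valeri \cite{DKV} in finite type. Our Whittaker condition is a periodic analogue of the iterated reductions in \cite{CDM}; see \cite{KPW} for Hamiltonian reductions between finite shifted Yangians. The comparison uses a degeneration to a Weyl algebra, in the spirit of Losev \cite{L}.

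We do not identify our target with the enveloping algebra of an iterated $W$-algebra. Nor do we prove that $\Phi$ restricts to the homomorphism of \cite{U}, which uses the completion by conformal degree. The main result that we use without proof is the Kac--Wakimoto theorem quoted in Section 5.

\section{Shifted affine Yangian}

Note that $\ep_1+\ep_2+\ep_3=0$. For $i,j\in\Z/n\Z$, we set
\begin{align*}
\zeta^+_{ij}(z)&=(z+\ep_1)^{\delta_{j,i}}(z+\ep_2)^{\delta_{j,i+1}}(z+\ep_3)^{\delta_{j,i-1}},\\
\zeta^-_{ij}(z)&=(z-\ep_1)^{\delta_{j,i}}(z-\ep_3)^{\delta_{j,i+1}}(z-\ep_2)^{\delta_{j,i-1}}.
\end{align*}

\begin{Definition}
The algebra $\Ymu$ is generated by the coefficients of
\[
X_i^\pm(u)=\sum_{s\geq0}X^\pm_{i,s}u^{-s-1},\qquad
H_i(u)=-\sum_{s\in\Z}H_{i,s}u^{-s-1}=u^{\mu_i}+(\text{lower powers of }u),
\]
subject to the relations
\begin{gather}
[H_i(u),H_j(v)]=0,\qquad [X^+_{i,s},X^-_{j,s'}]=\delta_{ij}H_{i,s+s'},\label{Y1}\\
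\zeta_{ij}^\pm(u-v)H_i(u)X_j^\pm(v)\sim\zeta^\mp_{ij}(u-v)X_j^\pm(v)H_i(u),\label{Y2}\\
\zeta_{ij}^\pm(u-v)X^\pm_i(u)X_j^\pm(v)\sim\zeta^\mp_{ij}(u-v)X_j^\pm(v)X^\pm_i(u),\label{Y3}\\
\sum_{\sigma\in S_m}[X^\pm_{i,s_{\sigma(1)}},\cdots[X^\pm_{i,s_{\sigma(m)}},X^\pm_{j,s}]\cdots]=0\qquad(j=i\pm1).\label{Y4}
\end{gather}
In \eqref{Y2} we compare the terms with negative powers of $v$, and in \eqref{Y3} those with negative powers of both variables. In \eqref{Y4}, $m=2$ if $n\geq3$, and $m=3$ if $n=2$. We set $\deg X^\pm_{i,s}=\mp1$ and $\deg H_{i,s}=0$.
\end{Definition}

For $n\geq3$, replacing $u$ by $u+i(\ep_2-\ep_3)/2$ in the $i$-th currents $(0\leq i<n)$ gives the usual relations. The parameters of \cite{U} are then $\hbar=-1$ and $\varepsilon=\hbar(k+N-n)$.

We will also use the functions
\[
\varphi_{ii}(z)=\frac{z-\ep_1}{z},\qquad\varphi_{i+1,i}(z)=\frac{z-\ep_2}{z+\ep_3},\qquad\varphi_{ji}(z)=1\quad(j\neq i,i+1).
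\]
They satisfy
\begin{equation}\label{phi}
\varphi_{i+1,j}(z-\ep_3)=\varphi_{ji}(-z)=\varphi_{ij}(z)\,\zeta^+_{ij}(z)/\zeta^-_{ij}(z).
\end{equation}

\section{The resolvent of $\widehat{\mathfrak{gl}}(N)$}

Define integers $a_i,b_i$ $(i\in\Z)$ by $b_0=0$, $b_i=b_{i-1}+r_i$ and $a_i=b_{i-1}+1$. For $a_i\leq p\leq b_i$, we set $\row(p)=i$ and $\col(p)=p-a_i+1$.

Let $\fg=\mathfrak{gl}(N)$ and $L=\fg[t^{\pm1}]$. As in \cite{U}, we use the form $\kappa(x,y)=k\operatorname{tr}(xy)+\operatorname{tr}(x)\operatorname{tr}(y)$. Let $U$ be the algebra generated by $L$ with the relations
\[
[xt^m,yt^{m'}]=[x,y]t^{m+m'}+m\delta_{m+m',0}\kappa(x,y).
\]
For $1\leq p,q\leq N$, we set
\[
E_{p+mN,q+m'N}=e_{pq}t^{m'-m}-mk\,\delta_{pq}\delta_{mm'}.
\]
When $E_{pq}$ is regarded as an element of $L$, the constant is dropped. For all $a,b,c,d\in\Z$, we have
\begin{equation}\label{comm}
[E_{ab},E_{cd}]=\sum_{m\in\Z}(\delta_{c,b+mN}E_{a+mN,d}-\delta_{d,a+mN}E_{c,b+mN})+\sum_{s\in\Z}s\,\delta_{b,a+sN}\delta_{c,d+sN}.
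\end{equation}

We set $\deg E_{pq}=\row(p)-\row(q)$. This refines to a multidegree in the lattice with basis $\mathbf 1_i$ $(i\in\Z/n\Z)$, in which $E_{a_{i+1},a_i}$ has multidegree $\mathbf 1_i$. All our constructions respect it.

A \emph{module} will mean a $\Z$-graded module which is bounded below. Maps of modules may be homogeneous of any degree. The degreewise completion $\widehat U$ of $U$ acts on every module.

Put $T_{pq}(u)=\delta_{pq}u+E_{pq}$, and let $G^{b_j}(u)$ be the inverse of the matrix $(T_{pq}(u))_{p,q\leq b_j}$, expanded in $u^{-1}$. Its entries lie in $\widehat U[[u^{-1}]]$, because $E_{cq}$ kills any given vector for $c\ll0$.

Let $p\mapsto p^*=a_{\row(p)}+b_{\row(p)}-p$ be the reversal of each row. The anti-involution $\tau(E_{pq})=E_{q^*p^*}$ reverses degrees. It extends to $\widehat U$, and $\tau(G^{b_j}_{pq})=G^{b_j}_{q^*p^*}$.

\begin{Theorem}\label{RTT}
Let $G=G^{b_j}$ and $b_j-N<a,b,c,d\leq b_j$. Then
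\begin{equation}\label{rtt}
(u-v)[G_{ab}(u),G_{cd}(v)]=G_{ad}(u)G_{cb}(v)-G_{ad}(v)G_{cb}(u).
\end{equation}
\end{Theorem}

This is an RTT form of the evaluation map; compare the explicit formulas in \cite{U5}. The operators $Y_1,Y_2$ below are of Cherednik type (cf.\ \cite{AST}).

\begin{proof}
Let $C$ have basis $e_p$ $(p\leq b_j)$, and put $e_p=0$ for $p>b_j$. For a module $M$, let $\Omega_1,\Omega_2$ be the operators on $C\otimes C\otimes M$ given by the matrix $(E_{pq})$ in the first and second factor. We set
\[
\Pi_m(e_b\otimes e_d)=e_{d-mN}\otimes e_{b+mN},\qquad \Sigma_s(e_b\otimes e_d)=e_{b-sN}\otimes e_{d+sN},
\]
and $A=\sum_{m\leq0}\Pi_m$, $A'=\sum_{m>0}\Pi_m$.

In the terms of \eqref{comm} with $m>0$, we may replace $E_{a+mN,d}$ by $E_{a,d-mN}$ and $E_{c,b+mN}$ by $E_{c-mN,b}$, since the two constants cancel. Then \eqref{comm} reads
\[
[\Omega_1,\Omega_2]=[A,\Omega_2]+[\Omega_1,A']+\sum_ss\Sigma_s.
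\]
If exactly one of $m,m'$ is positive, then $\Pi_m\Pi_{m'}=\Sigma_{m-m'}$. Hence $[A,A']=-\sum_ss\Sigma_s$, and $[\Omega_1-A,\Omega_2-A']=0$.

Thus $Y_1=\Omega_1-\sum_{m<0}\Pi_m$ and $Y_2=\Omega_2-A'$ satisfy $\Pi_0Y_1\Pi_0=Y_2$ and $[Y_1,Y_2]=[\Pi_0,Y_2]$. With $\mathsf R=u-v-\Pi_0$, these give $\mathsf R(u+Y_1)(v+Y_2)=(v+Y_2)(u+Y_1)\mathsf R$. Therefore
\begin{equation}\label{YY}
(u+Y_1)^{-1}(v+Y_2)^{-1}\mathsf R=\mathsf R\,(v+Y_2)^{-1}(u+Y_1)^{-1}.
\end{equation}

For $b>b_j-N$, the operator $Y_2$ agrees with $\Omega_2$ on $e_b\otimes C\otimes M$. The image of $Y_1-\Omega_1$ only involves second indices at most $b_j-N$. So, for $a,b,c,d$ as in the statement, the entry of $(u+Y_1)^{-1}(v+Y_2)^{-1}$ in row $(a,c)$ and column $(b,d)$ is $G_{ab}(u)G_{cd}(v)$. The other product is treated symmetrically, and \eqref{YY} gives \eqref{rtt}.
\end{proof}

The relation \eqref{rtt} passes to the submatrix $\mathsf S$ formed by any chosen rows and columns. If $\mathsf S$ has an inverse $\mathsf T$, the relation can be rewritten as
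\begin{equation}\label{mixed}
(u-v)[\mathsf T_{ab}(u),\mathsf S_{cd}(v)]=\delta_{cb}(\mathsf T(u)\mathsf S(v))_{ad}-\delta_{ad}(\mathsf S(v)\mathsf T(u))_{cb}.
\end{equation}

\begin{Corollary}\label{commute}
If $b_j-N<a,b\leq b_i<c,d\leq b_j$, then $[G^{b_i}_{ab}(u),G^{b_j}_{cd}(v)]=0$.
\end{Corollary}
\begin{proof}
Take for $\mathsf S$ the whole $N\times N$ matrix of Theorem~\ref{RTT}. By the Schur complement formula, the $G^{b_i}_{ab}$ are the entries of the inverse of $(\mathsf T_{ab})_{a,b\leq b_i}$. Now apply \eqref{mixed}.
\end{proof}

\section{Currents acting on Whittaker vectors}

Let $f=\sum e_{p+1,p}$, the sum over $1\leq p<N$ with $\row(p)=\row(p+1)$. We set $\chi(xt^m)=-\delta_{m,0}\operatorname{tr}(fx)$, and $\bar x=x-\chi(x)$ for $x\in L$. We use the subalgebras
\[
\fa=\langle E_{pq}\mid p\geq q\rangle,\qquad L^+=\langle E_{pq}\mid p<q\rangle,\qquad\fm=\langle E_{pq}\mid p<q,\ \col(q)>1\rangle
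\]
of $L$. Subscripts on graded spaces refer to the degree. The functional $\chi$ is a character of $L^+$.

A \emph{Whittaker vector} of a module $M$ is an element of
\[
\Wh(M)=\{\eta\in M\mid\bar x\eta=0\text{ for all }x\in\fm\}.
\]
For $l\geq0$, we set
\[
P_l=U/(U\bar{\fm}+U\cdot U(L^+)_{<-l})
\]
and denote its generator by $1_l$. The module $P_l$ lies in degrees $\geq-l$. A homogeneous $\eta\in\Wh(M)$ is the image of $1_l$ under a unique map $P_l\to M$ whenever $M_{<\deg\eta-l}=0$. Identities on Whittaker vectors can therefore be checked in the modules $P_l$.

We filter $U$ by \emph{weight}, giving $\bar E_{pq}$ the weight $\frac12+\col(p)-\col(q)$. By the PBW theorem, $\gr U$ is generated by $L$ with the relations $xy-yx=\omega(x,y)$, where $\omega(x,y)=\chi([x,y])$. Moreover,
\begin{equation}\label{grP}
\gr P_l=\Sym(\fa)\otimes\Sym(L^+/\fm)_{\geq-l}.
\end{equation}
We call the image of an element in $\gr$ its \emph{symbol}. The generators of degree $0$ in \eqref{grP} have positive weight. Hence the filtration of $P_l$ is bounded below in each degree.

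Consider Laurent polynomials in $u,v$ whose coefficients are homogeneous operators on $P_l$ raising the weight by a bounded amount. Give $u$ and $v$ weight $1$, and let $\mathcal E$ be the completion of this ring with respect to the weight, taken in each degree. A series in $u$ belonging to $\mathcal E$ sends each vector into $P_l((u^{-1}))$.

For $\rho\in\Z$, let $G^\rho(u)$ be the inverse of the submatrix of $T(u)$ with rows $p\leq\rho$ and columns in
\[
J_\rho=\{q\leq\rho+1\}\setminus\{a_{\row(\rho+1)}\}.
\]
This inverse exists over $\mathcal E$. Indeed, the corresponding submatrix of $(\delta_{pq}u+\chi(E_{pq}))$ is block diagonal and invertible over $\C[u^{\pm1}]$. If $G_0$ is its inverse, then
\begin{equation}\label{neumann}
G^\rho=G_0-G_0\bar EG_0+G_0\bar EG_0\bar EG_0-\cdots.
\end{equation}
The $(p,q)$ entry of the term with $m$ factors $\bar E$ has weight at most $\col(p)-\col(q)-1-m/2$. For $\rho=b_j$ we recover the matrix of Section 3. In that case $(G_0)_{pq}=u^{p-q-1}$ for $p\leq q$ in the same row, and the other entries of $G_0$ vanish. Entries of $G^\rho$ with indices out of range are understood to be zero.

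Let $G=G^\rho$ and $a<b$. Assume that $\col(b)>1$ or $\rho=b_j$. Applying \eqref{comm} to $[E_{ab},G]=-G[E_{ab},T]G$, we obtain
\begin{gather}
[E_{ab},G_{pq}]=\sum_m(\delta_{p,b+mN}G_{a+mN,q}-\delta_{q,a+mN}G_{p,b+mN})+Z^{ab}_{pq},\label{cov}\\
Z^{ab}_{pq}=\sum_{m:\ b+mN\notin J_\rho}\ \sum_{c\leq\rho}G_{pc}E_{c,b+mN}G_{a+mN,q}-s\sum_{c\leq\rho}G_{pc}G_{c-sN,q}.\nonumber
\end{gather}
Here $s=(b-a)/N$ if this is an integer, and $s=0$ otherwise. If $\rho=b_j$, then \eqref{cov} also holds with $Z^{ab}_{pq}=0$ for all $a,b$ in the same row.

\begin{Lemma}\label{anomaly}
If $E_{ab}\in\fm$, $p\in J_\rho$, $\rho-N<q\leq\rho$ and $\eta\in\Wh(P_l)$, then $Z^{ab}_{pq}\eta=0$.
\end{Lemma}
\begin{proof}
Consider a term of the first sum in $Z^{ab}_{pq}$, with $a'=a+mN\in J_\rho$ and $b'=b+mN>\rho+1$. We have $E_{cb'}\eta=0$. So we may replace $E_{cb'}G_{a'q}$ by the commutator and apply \eqref{cov} again. There are three kinds of terms.

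The terms $\delta_{q,c+m'N}G_{a',b'+m'N}$ vanish. Indeed, $q>\rho-N$ forces $m'\geq0$, and then $b'+m'N>\rho$.

The terms $\delta_{a',b'+m'N}G_{c+m'N,q}$ occur only if $b-a=sN$, and then give $G_{c-sN,q}$. In that case exactly $s$ values of $m$ occur. So these terms cancel the last sum in $Z^{ab}_{pq}$.

What remains is
\[
Z^{ab}_{pq}\eta=\sum_{m,c}G_{pc}Z^{cb'}_{a'q}\eta.
\]
For some constant $C$, all the $Z^{ab}_{pq}\eta$ have weight at most $C+\col(a)-\col(b)+\col(p)$. The recursion gives the same bound with $C-1$. Hence they all vanish.
\end{proof}

\begin{Lemma}\label{four}
Let $G=G^{b_j}$ and $\eta\in\Wh(P_l)$.
\begin{enumerate}
\item If $\col(p)=1$, the coefficients of $G_{p,b_j}(u)\eta$ are Whittaker vectors.
\item For $\row(c)=j$, there is a monic $\gamma_c\in U(L_0)[u]$ of degree $b_j-c$ such that $G_{pc}\eta=\gamma_cG_{p,b_j}\eta$ for all $\eta$ and all $p$ with $\col(p)=1$.
\item If $p<a_j$, then $G_{p,b_j}(u)\eta=-\sum_{c<a_j}G^{b_{j-1}}_{pc}(u+r_j-1)E_{c,a_j}G_{a_j,b_j}(u)\eta$.
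\item If $p<a_j$, then $G^{b_j-1}_{p,b_{j-1}}(u)\eta=G^{b_{j-1}}_{p,b_{j-1}}(u+r_j-1)\eta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) follows from Lemma~\ref{anomaly}, since the sum over $m$ in \eqref{cov} vanishes.

(2) Let $a_j<c\leq b_j$. The identity $(GT)_{pc}\eta=0$ gives $G_{p,c-1}\eta=\sum_{d=c}^{b_j}G_{pd}T_{dc}\eta$. By \eqref{cov}, $G_{pd}T_{dc}=T_{dc}G_{pd}+G_{pc}$. The claim follows by descending induction on $c$.

(3) Put $w_p=G_{p,b_j}\eta$. Lemma~\ref{anomaly} gives
\begin{equation}\label{column}
\bar E_{pc}w_c=w_p\qquad(p<c,\ a_j<c\leq b_j).
\end{equation}
For $p<a_j$, the equation $\sum_cT_{pc}w_c=0$ therefore becomes $\sum_{c<a_j}T_{pc}(u+r_j-1)w_c=-E_{p,a_j}w_{a_j}$.

(4) Let $a_j\leq\rho<b_j$ and $q=b_{j-1}$, and put $w_p=G^\rho_{pq}\eta$. Lemma~\ref{anomaly} gives $E_{c,\rho+1}w_{\rho+1}=w_c$ for $c<\rho$. Since $J_\rho=J_{\rho-1}\cup\{\rho+1\}$, we obtain
\[
\sum_{p\in J_{\rho-1}}T_{cp}(u+1)w_p=\delta_{cq}\eta\qquad(c<\rho).
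\]
Thus $G^\rho_{pq}(u)\eta=G^{\rho-1}_{pq}(u+1)\eta$ for $p\in J_{\rho-1}$. Apply this $r_j-1$ times.
\end{proof}

We put $u_j=u-b_j-j\ep_2$ and
\[
S_{ij}(u)=G^{b_m}_{a_i,b_j}(u_m),\qquad m=\max(i,j).
\]
Then $\tau(S_{ij})=S_{ji}$, and $S_{ij}$ commutes with $\fm_0$. Since $T_{p+N,q+N}(u)=T_{pq}(u-k)$, we have $S_{i+n,j+n}=S_{ij}$. By Lemma~\ref{four}(2) with $c=a_j$, on Whittaker vectors we have
\begin{equation}\label{leading}
S_{jj}(u)=u^{-r_j}(1+O(u^{-1})),\qquad S_{ij}(u)=-u^{-r_j-1}(E_{a_i,a_j}+O(u^{-1}))\quad(i<j).
\end{equation}

\begin{Definition}
Let $[\ \cdot\ ]_-$ denote the part with negative powers of the variable. We define series with coefficients in $\widehat U$ by
\begin{gather*}
D_i(u)=u^{r_i}\bigl(1+[u^{r_i}S_{ii}(u)]_-\bigr)^{-1},\qquad H_i(u)=D_i(u)^{-1}D_{i+1}(u-\ep_3),\\
X_i^-(u)=-[S_{i+1,i}(u+\ep_2)D_{i+1}(u+\ep_2)]_-,\qquad X_i^+(u)=\tau(X_i^-(u)).
\end{gather*}
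Let $\mathcal Y\subset\widehat U$ be generated by the coefficients of all $D_i$ and $X^\pm_i$. Let $\mathcal B\subset\mathcal Y$ be generated by those of all $D_i$ and $X_i^+$.
\end{Definition}

We have $\tau(D_i)=D_i$, and $D_i=S_{ii}^{-1}$ on Whittaker vectors.

\begin{Theorem}\label{currents}
The algebra $\mathcal Y$ preserves Whittaker vectors. On these vectors the coefficients of the $D_i(u)$ commute, and
\begin{gather}
D_j(u)^{\mp1}X_i^\pm(v)D_j(u)^{\pm1}=[\varphi_{ji}(u-v)X_i^\pm(v)]_-,\label{DX}\\
[X^+_{i,s},X^-_{i,s'}]=H_{i,s+s'},\label{XX}\\
X_i^+(u)=\sum_{c\leq b_i}G^{b_i}_{a_i,c}(u_i)E_{c,a_{i+1}}.\label{Xplus}
\end{gather}
In \eqref{DX}, $\varphi_{ji}$ is expanded in $u^{-1}$, and $[\ \cdot\ ]_-$ refers to $v$.
\end{Theorem}
\begin{proof}
By Lemma~\ref{four}(1), $\mathcal B$ preserves Whittaker vectors. Let $x=E_{ab}\in\fm$ and let $\eta$ be a Whittaker vector. By Lemma~\ref{anomaly}, the series $\bar xS_{i+1,i}D_{i+1}\eta$ is zero or has the form $-G^{b_{i+1}}_{a_{i+1},c}(u_{i+1})D_{i+1}(u)\eta$ with $\row(c)=i+1$. This is a polynomial in $u$ by Lemma~\ref{four}(2). Hence $\bar xX_i^-(u)\eta=0$.

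The commutativity of the $D_i$ follows from \eqref{rtt} and Corollary~\ref{commute}. If $j\not\equiv i,i+1$, we may take $i+1-n<j<i$, and then \eqref{DX} also follows from Corollary~\ref{commute}.

For the other relations we work in $\mathcal E$. Let $\mathsf S(u)$ be the submatrix of $G^{b_{i+1}}(u_{i+1}-\ep_3)$ with rows $a_i,a_{i+1}$ and columns $b_i,b_{i+1}$. By \eqref{neumann}, $\mathsf S(u)\operatorname{diag}(u^{r_i},u^{r_{i+1}})$ is the identity modulo negative weight. So it has a Gauss decomposition
\[
\mathsf S=\begin{pmatrix}d_1^{-1}+x^+d_2^{-1}x^-&-x^+d_2^{-1}\\-d_2^{-1}x^-&d_2^{-1}\end{pmatrix},\qquad
\mathsf T=\mathsf S^{-1}=\begin{pmatrix}d_1&d_1x^+\\x^-d_1&d_2+x^-d_1x^+\end{pmatrix}.
\]
We substitute this into \eqref{mixed}, as in \cite[Lemma 5.4]{BK1}. The pair $(\mathsf T_{11},\mathsf S_{22})$ gives $[d_1(u),d_2(v)]=0$. The pairs $(\mathsf T_{11},\mathsf S_{12})$, $(\mathsf T_{12},\mathsf S_{22})$ and their transposes give the first two lines below. The pair $(\mathsf T_{12},\mathsf S_{21})$ then gives the third.
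\begin{align*}
(u-v)[d_m(u),x^+(v)]&=(-1)^md_m(u)(x^+(u)-x^+(v)),\\
(u-v)[d_m(u),x^-(v)]&=(-1)^m(x^-(v)-x^-(u))d_m(u),\\
(u-v)[x^+(u),x^-(v)]&=d_1(u)^{-1}d_2(u)-d_1(v)^{-1}d_2(v).
\end{align*}

Let us identify these series on Whittaker vectors. Clearly $d_2(u)=D_{i+1}(u-\ep_3)$. The series $d_1^{-1}$ is a Schur complement, so it equals $G^{b_{i+1}-1}_{a_i,b_i}(u_{i+1}-\ep_3)$. Hence $d_1(u)=D_i(u)$ by Lemma~\ref{four}(4). Setting $v=u-1$ in \eqref{rtt} gives $\mathsf S_{21}(u)\mathsf S_{22}(u-1)=\mathsf S_{22}(u)\mathsf S_{21}(u-1)$. This identity and its image under $\tau$ give
\[
x^-(u)=-\mathsf S_{21}(u-1)d_2(u-1),\qquad x^+(u)=-d_2(u-1)\mathsf S_{12}(u-1).
\]
Thus $[x^-]_-=X_i^-$, and $x^+=X_i^+$ by \eqref{leading}.

Now take the negative powers of $v$ in the three relations. We obtain \eqref{DX} and \eqref{XX}. Finally, \eqref{Xplus} follows from $x^+=-\mathsf S_{12}d_2$ and Lemma~\ref{four}(3).
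\end{proof}

On Whittaker vectors we have $\prod_{j=0}^{n-1}H_{i+j}(u-j\ep_3)=D_i(u-n\ep_3)/D_i(u)$. Solving recursively, we find:
\begin{equation}\label{DH}
\text{if $\ep_3\neq0$, the coefficients of the $D_i$ are polynomials in those of the $H_j$.}
\end{equation}

\section{$W$-algebras of type $A$}

We grade $\fg$ by $e_{pq}\in\fg_{\col(q)-\col(p)}$. An element of $\fg^f$ is determined by its columns $a_1,\dots,a_n$. Hence $\fg^f\cap\fg_{>0}=0$, and the grading is an even good grading for $f$.

The algebra $\W$ is the zeroth cohomology of the tensor product of $V^\kappa(\fg)$ with the ghosts $\psi_x,\psi_x^*$, where $x$ runs over the matrix units in $\fg_{>0}$. The differential $Q$ is the residue of
\[
\sum_x(x(z)+\operatorname{tr}(fx))\psi_x^*(z)-\tfrac12\sum_{x,y}\psi_x^*(z)\psi_y^*(z)\psi_{[x,y]}(z).
\]
For $x\in\fg_j$, the fields $x,\psi_x,\psi_x^*$ have conformal weights $1-j,1-j,j$. We expand a field of conformal weight $\Delta$ as $\sum_mA_mz^{-m-\Delta}$. We need the following consequence of \cite[Theorem 4.1]{KW}.

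\begin{Theorem}[Kac--Wakimoto]\label{KWth}
Let $k\in\C$, and let $y$ run over a homogeneous basis of $\fg^f$. Then $\W$ is strongly generated by cocycles $W_y$ of the same conformal weight as $y$. The difference $W_y-y$ is a sum of normally ordered monomials in $\fg_{\leq0}$ and the ghosts, each with at least two factors or at least one derivative.
\end{Theorem}

We choose the $y$ and $W_y$ to be eigenvectors of the diagonal torus centralizing $f$. We include the elements $e_{b_i,a_j}$ $(1\leq i,j\leq n)$ in the basis. For $x=yt^m$, we write $W(x)=(W_y)_m$ and give this mode the degree of $x$. The algebra $\mathcal U(\W)$ is defined as in \cite{MNT}, using this degree for the completion.

Put $\mathcal A=\mathcal U(\W)\widehat\otimes\mathcal D$. By the Stone--von Neumann lemma, its modules are the spaces $K\otimes\F$, where $K$ is a $\W$-module. A homogeneous element of $\mathcal A$ is the same as a family of homogeneous operators on these spaces commuting with all maps of $\W$-modules. Indeed, such a family is recovered from its values on the generators of the modules $\mathcal A/\overline{\mathcal A\mathcal A_{<-l}}$.

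We now record some linear algebra for $\omega$. Its radical is $\fz=\fg^f[t^{\pm1}]$, and $\fz\cap\fm=0$. Let $\fn=\fg_{>0}[t^{\pm1}]$, with subscripts on $\fn$ and $\fz$ referring to the degree. Then $\fn^\perp=\fn\oplus\fz$ and $\fn_{\leq0}\subset\fm$. Choose a subspace $\fc$, homogeneous for the weight and the multidegree, such that
\[
L^+=\fm\oplus\fz_{<0}\oplus\fc.
\]
The space $\fc^*=\fn_{>0}\cap\fm^\perp$ is dual to $\fc$ under $\omega$, and $\fa\cap\fm^\perp=\fz_{\geq0}\oplus\fc^*$.

In the block $(i,j)$ with $i<j$, the spaces $L^+/\fm$ and $\fz$ have dimensions $r_i$ and $\min(r_i,r_j)$. So we may identify $\F$ with the graded dual of $\Sym(\fc)$.

Next we recall the Drinfeld--Sokolov reduction of a $U$-module $M$, in a form close to the ``$-$'' reduction of \cite{Ar}. Let $h\in\fg$ define the grading of $\fg$. We make $M$ a $V^\kappa(\fg)$-module by $x_m=xt^m+\delta_{m,0}\kappa(h,x)$. The ghost modes are indexed by the root vectors $x\in\fn$. Let $\Lambda$ be their Fock space whose vacuum $|0\rangle$ is killed by $\psi_x$ for $x\in\fn_{\leq0}$ and by $\psi_x^*$ for $x\in\fn_{>0}$. It is nonnegatively graded with finite-dimensional pieces.

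We set $\mathsf H(M)=H^0(M\otimes\Lambda,Q)$, which is a $\W$-module. Since $\fn_{\leq0}\subset\fm$, there is a natural map
\[
\theta_0\colon\Wh(M)\to\mathsf H(M),\qquad\eta\mapsto[\eta\otimes|0\rangle].
\]

\begin{Lemma}\label{gr}
We have
\begin{align*}
\gr\Wh(P_l)&=\Sym(\fz_{\geq0}\oplus\fc^*)\otimes\Sym(\fz_{<0}\oplus\fc)_{\geq-l},\\
\gr\mathsf H(P_l)&=\Sym(\fz_{\geq0})\otimes\Sym(\fz_{<0}\oplus\fc)_{\geq-l}.
\end{align*}
The map $\gr\theta_0$ sets $\fc^*$ to zero. The mode $W(x)$ acts on $\gr\mathsf H(P_l)$ as multiplication by $x$.
\end{Lemma}
\begin{proof}
Give $\psi_x$ the weight of $\bar x$, and $\psi_x^*$ the opposite weight. Then $Q$ preserves the filtration, and its cubic term lowers it. So $\gr Q=\sum_xx\psi_x^*$. By \eqref{grP}, the graded complex is the tensor product of $\Sym(L^+/\fm)_{\geq-l}$ with the free supercommutative algebra on the complex
\[
\fn_{>0}\hookrightarrow\fa\xrightarrow{\ \omega\ }(\fn_{\leq0})^*.
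\]
The only cohomology of this three-term complex is $\fz_{\geq0}$, in the middle. The filtration is bounded below in each degree, so the spectral sequence converges. This gives the second formula.

The same argument applies to the Chevalley--Eilenberg complex of $\fm$, with the surjection $\fa\to\fm^*$ in place of the three-term complex. It gives the first formula and the description of $\gr\theta_0$.

For a field in $\fg_{\leq0}$ or a ghost, of conformal weight $\Delta$, the modes have weight at most $\Delta-\frac12$. So a monomial of conformal weight $\Delta$ with $m$ factors and $s$ derivatives has modes of weight at most $\Delta-s-m/2$. The last claim now follows from Theorem~\ref{KWth}.
\end{proof}

\begin{Theorem}\label{morita}
There is a degree-preserving homomorphism $\Psi\colon\mathcal Y\to\mathcal A$ which kills every element acting as zero on all Whittaker vectors. There are natural $\mathcal Y$-linear maps
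\[
\theta\colon\Wh(M)\to\mathsf H(M)\otimes\F,
\]
and these are bijective for $M=P_l$.
\end{Theorem}
\begin{proof}
Let $\xi$ run over a monomial basis of $\Sym(\fc)$. The maps $\mathsf H(P_{l+1})\to\mathsf H(P_l)$ are surjective on symbols. So we can choose classes $h_\xi\in\mathsf H(P_l)$ with symbol $\xi$, compatibly for all $l$. We take $h_1=\theta_0(1_l)$.

Let $\mathcal P_l$ be the universal $\W$-module which lies in degrees $\geq-l$ and is generated by a vector of degree $0$. Commutators of modes lower the filtration by total conformal weight of the generators. Hence $\mathcal P_l$ is spanned by the ordered monomials in the $W(x)$ whose factors of negative degree stand on the right and have total degree $\geq-l$. The classes $h_\xi$ define a map
\begin{equation}\label{free}
\bigoplus_{\deg\xi\geq-l}\mathcal P_{l+\deg\xi}\to\mathsf H(P_l).
\end{equation}
By Lemma~\ref{gr}, it sends this spanning set to a basis. So it is an isomorphism. For every $\W$-module $K$, evaluation on the $h_\xi$ now gives
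\[
\varinjlim_l\Hom_\W(\mathsf H(P_l),K)=K\otimes\F.
\]

A homogeneous $y\in\mathcal Y$ defines maps $P_{l'}\to P_l$, $1_{l'}\mapsto y1_l$, for $l'\gg l$. Apply $\mathsf H$ and precompose. This gives a left action of $\mathcal Y$ on the direct limit, natural in $K$, and hence the homomorphism $\Psi$. The map $\theta$ is obtained by applying $\mathsf H$ to $\Wh(M)=\varinjlim\Hom_U(P_l,M)$. It is $\mathcal Y$-linear by construction.

For $M=P_l$, the map $\theta$ is filtered. On symbols it sends $\eta$ to the function $\xi\mapsto(\xi\eta)|_{\fc^*=0}$. Here an element of $\fc$ acts as a derivative in $\fc^*$ plus a multiplication. So $\gr\theta$ is triangular with respect to the polynomial degree in $\fc^*$, which is bounded in each degree. Its diagonal part is the isomorphism $\Sym(\fc^*)\cong\F$. Hence $\theta$ is bijective.
\end{proof}

\section{Generation of the Whittaker vectors}

For $i\leq j$ and $1\leq s\leq r_i$, let $g_{ij}^{(s)}$ be the coefficient of $u^{-r_j-s}$ in $-S_{ij}(u)$. By \eqref{neumann}, it has weight $s-\frac12$ and symbol
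\begin{equation}\label{symbol}
\sum E_{pq}\qquad(\row(p)=i,\ \row(q)=j,\ \col(p)-\col(q)=s-1).
\end{equation}
Likewise, the symbol of $\tau(g_{ij}^{(s)})$ is the image of \eqref{symbol} under $\tau$.

Let $1\leq i\leq n$. The symbols with $j=i$ form a basis of $\fz_0$, and those with $j>i$ give a basis of $L^+/\fm$. By a \emph{word} $g$ we mean an ordered monomial in the $g_{ij}^{(s)}$ with $j>i$.

Let $R=\Wh(P_0)_0$, the ring of degree-preserving endomorphisms of $P_0$. By Lemma~\ref{gr}, it is the polynomial ring in the first $r_j$ nonleading coefficients of the series $D_j(u)1_0$ $(1\leq j\leq n)$, and $\Wh(P_0)$ is free over $R$.

In fact $D_j(u)1_0$ is a polynomial in $u$. To see this, take $\eta$ of lowest degree in \eqref{column}, so that $w_p=0$ for $p<a_j$. The rows $a_j\leq c\leq b_j$ of $TG=1$ then read
\[
w_{c+1}=(b_j-c)w_c+\sum_{d=a_j}^cT_{cd}w_d,
\]
where $w_{b_j+1}$ stands for $\eta$. So $\eta$ is obtained from $w_{a_j}=G_{a_j,b_j}\eta$ by an operator polynomial in $u$. The recursion also shows that the image of $D_j(u)1_0$ under the Miura projection to the diagonal matrices is $\prod_{\row(c)=j}(u+E_{cc}-c-j\ep_2)$.

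For $\alpha\in\C^N$, let $\C_\alpha$ be the character of $R$ given by $D_j(u)\mapsto p_j(u)$. By \eqref{free}, $\mathsf H(P_0)=\mathcal P_0$, and $\theta_0$ identifies $R$ with its degree $0$ part. Hence the Verma modules of $\W$ are the modules $\M_\alpha=\mathcal P_0\otimes_R\C_\alpha$. Theorem~\ref{morita} gives an isomorphism of $\mathcal Y$-modules
\begin{equation}\label{V}
V_\alpha:=\Wh(P_0)\otimes_R\C_\alpha\cong\M_\alpha\otimes\F.
\end{equation}

For a word $g$ of degree $-l$, the vector $g1_l$ is a Whittaker vector of lowest degree. So it defines a map $P_0\to P_l$. Comparing symbols, and putting $P_{-1}=0$, we obtain
\begin{equation}\label{kernel}
\ker(P_l\to P_{l-1})=\bigoplus_{\deg g=-l}Ug1_l,\qquad Ug1_l\cong P_0.
\end{equation}

The rest of this section proves the following theorem.

\begin{Theorem}\label{generation}
If $\ep_3\neq0$, then $\Wh(P_l)=\mathcal Y1_l$ for all $l$.
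\end{Theorem}

\begin{Lemma}\label{raising}
If $\ep_3\neq0$, every word acts on Whittaker vectors as an element of $\mathcal B$.
\end{Lemma}
\begin{proof}
We work on Whittaker vectors. Put $B_{ij}=S_{ij}D_j$ for $i<j$. By \eqref{leading}, $B_{ij}=O(u^{-1})$ and $X^+_{i-1,0}=E_{a_{i-1},a_i}$. By \eqref{cov} and Lemma~\ref{four}(3), for $i\leq j$ we have
\[
[E_{a_{i-1},a_i},S_{ij}(u)]D_j(u)=
\begin{cases}
B_{i-1,j}(u)&\text{if }n\nmid j-i+1,\\
B_{i-1,j}(u)-B_{i,j+1}(u-\ep_3)&\text{if }n\mid j-i+1.
\end{cases}
\]
We show by induction on $m$ that the coefficients of all $B_{i,i+m}$ come from $\mathcal B$. If $n\nmid m$, the first case applies. If $n\mid m$, we add $n$ consecutive shifted instances of the second case and obtain $B_{i,i+m}(u)-B_{i,i+m}(u-n\ep_3)$. Since $\ep_3\neq0$ and $B_{i,i+m}=O(u^{-1})$, the coefficients of this difference span those of $B_{i,i+m}$.
\end{proof}

We pass from raising to lowering operators by means of $\tau$. Let
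\[
\fm'=\tau(\fm_{<0})=\langle E_{pq}\mid\row(p)>\row(q),\ p\neq b_{\row(p)}\rangle.
\]
This subalgebra is normalized by $\fm_0$. Let $\pi\colon P_0\to P_0/\fm'P_0$ be the projection.

\begin{Lemma}\label{transpose}
Suppose that $y\in\widehat U$ has degree $-l$, commutes with $\fm_0$, and kills $1_l$. Then $\pi(\tau(y)1_0)=0$.
\end{Lemma}
\begin{proof}
For an arbitrary representation $E$ of $L_0$, placed in degree $0$, let $I(E)$ be the quotient of the induced module $U\otimes_{U(L_{\leq0})}E$ by the image of $\fm'$. As a representation of $\fm_0$,
\[
I(E)=\bigl(U(L_{>0})/\fm'U(L_{>0})\bigr)\otimes E.
\]
The element $\tau(y)$ defines a natural $\fm_0$-linear map $E\to I(E)$.

By assumption, $y$ lies in $U\bar\fm$ plus the closure of $UU_{<-l}$. So $\tau(y)$ acts on $E$ as an element of $\fm'U+\bar\fm_0U$. Hence our map is zero on the $\chi$-twisted homology $H_0(\fm_0,\ \cdot\ )$.

The functor $I$ is exact, and it sends free $U(L_0)$-modules to free $U(\fm_0)$-modules. By dimension shifting, our map is zero on all twisted homology groups. Since $\fm_0$ is finite-dimensional and nilpotent, the top homology is the space of vectors killed by $\bar\fm_0$. Now take $E=(P_0)_0$ and the vector $1_0$.
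\end{proof}

\begin{proof}[Proof of Theorem~\ref{generation}]
First we show that $\fm'\cap\fm^\perp=0$. Let $y=\sum y_{pq}E_{pq}$ lie in one block of positive degree. For $\col(c)>1$, orthogonality to $E_{qc}\in\fm$ means $y_{c-1,q}=y_{c,q+1}$, where entries outside the block are zero. If $y\in\fm'$, the last row of the block vanishes, and so $y=0$. By Lemma~\ref{gr}, $\pi$ is therefore injective on $\Wh(P_0)$ and preserves weights there.

The symbols of the vectors in $P_0/\fm'P_0$ killed by $\bar\fm_0$ lie in $\Sym(L_{>0}/\fm')\otimes\Sym(\fz_0)$. The symbols of the $\tau(g_{ij}^{(s)})$ with $j>i$ give a basis of $L_{>0}/\fm'$. Hence these vectors are spanned over $R$ by the $\pi(\tau(g)1_0)$, where $g$ is a word. By Lemmas~\ref{raising} and~\ref{transpose}, they all lie in $\pi(\tau(\mathcal B)1_0)$. Thus $\Wh(P_0)=\tau(\mathcal B)1_0$.

By \eqref{kernel} and Lemma~\ref{raising}, $\mathcal Y1_l$ now contains every Whittaker vector in the kernel of $P_l\to P_{l-1}$. The theorem follows by induction on $l$.
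\end{proof}

\section{Verma modules and affine Laumon spaces}

In this section $(k,\alpha)$ is generic. Let $\lambda=(\lambda^1,\dots,\lambda^N)$ be a tuple of Young diagrams. The box $(s,s')\in\Z_{\geq0}^2$ of $\lambda^c$ has \emph{position} $\alpha_c+s\ep_1+s'\ep_2$ and \emph{colour} $\row(c)+s'\in\Z/n\Z$. By genericity, the position determines the box. The notation $\lambda\vdash\beta$ means that $\lambda$ has $\beta_i$ boxes of colour $i$.

We regard boxes as elements of the group ring of $\C\times\Z/n\Z$, written multiplicatively, with the involution $*$ given by inversion. Put $t_1=(\ep_1,0)$ and $t_2=(\ep_2,1)$. Let $A$ be the sum of the $N$ boxes $(0,0)$, and $K_\lambda$ the sum of the boxes of $\lambda$. Then
\[
\Gamma_\lambda:=A-(1-t_1)(1-t_2)K_\lambda=\sum_{\square\text{ addable}}\square-t_1t_2\sum_{\square\text{ removable}}\square.
\]

Let $\psi_{\lambda,i}(u)$ be the monic rational function whose divisor is the part of $\Gamma_\lambda$ of colour $i$. Thus $\psi_{\emptyset,i}=p_i$. If $\square$ is addable, of colour $i$ and position $z$, then
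\[
\psi_{\lambda+\square,j}(u)=\varphi_{ji}(u-z)\psi_{\lambda,j}(u).
\]
Moreover, $\psi_{\lambda,i}$ has a simple zero at $z$, and $\psi_{\lambda,i+1}(z-\ep_3)\neq0,\infty$.

The tangent character $T_\lambda$ of the affine Laumon space is the part of colour $0$ of
\[
K_\lambda^*A+t_1t_2A^*K_\lambda-(1-t_1)(1-t_2)K_\lambda^*K_\lambda;
\]
see \cite[(2.28), (2.38)]{KT}, where $V=K_\lambda^*$ and $W=A^*$. The difference $T_{\lambda+\square}-T_\lambda$ is the part of colour $0$ of $(\square^*\Gamma_\lambda-1)+t_1+t_1t_2\square\Gamma_\lambda^*$. Therefore
\begin{equation}\label{euler}
\eu(T_{\lambda+\square})=(-1)^{r_i-1}\psi'_{\lambda,i}(z)\,\psi_{\lambda,i+1}(z-\ep_3)\eu(T_\lambda).
\end{equation}

\begin{Lemma}\label{GT}
The module $V_\alpha$ has a basis $|\lambda\rangle$ on which $D_i(u)$ acts by $\psi_{\lambda,i}(u)$. The current $X_i^-(u)$ adds a box of colour $i$, and $X_i^+(u)$ removes one. Each such matrix coefficient is a nonzero multiple of $1/(u-z)$, where $z$ is the position of the box. In particular, $V_\alpha$ is irreducible over $\mathcal Y$.
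\end{Lemma}
\begin{proof}
By Lemma~\ref{gr}, $V_\alpha$ has the graded dimension of a polynomial ring with $N$ generators in each positive degree. So its degree $l$ part has dimension equal to the number of $\lambda$ with $l$ boxes.

Consider the components $\xi_s$ of the $X^-_{i,s}$ between two joint generalized eigenspaces of the $D_j$, with eigenvalues $\psi$ and $\tilde\psi$. By \eqref{DX} with $j=i$, there is a linear operator $\sigma$ on their span with $\sigma\xi_s=\xi_{s+1}$. Conjugation by $D_j(u)$ acts on this span as $\varphi_{ji}(u-\sigma)$. Hence the component $(v-\sigma)^{-1}\xi_0$ of $X_i^-(v)$ is rational. It can have a pole at $z$ only if $\tilde\psi_j(u)=\varphi_{ji}(u-z)\psi_j(u)$ for all $j$. The same holds for $X_i^+$ in the opposite direction.

The element $(1-t_1)(1-t_2)$ is not a zero divisor. So the $\psi_\lambda$ are distinct, and two of them are related as above only if the diagrams differ by the corresponding box.

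Suppose that the basis has been found in degrees $\leq l$. Let $\lambda$ have $l$ boxes, and let $\square$ be addable, of colour $i$ and position $z$. By \eqref{XX},
\begin{equation}\label{residue}
\langle\lambda|[X^+_{i,0},X^-_i(v)]|\lambda\rangle=-[\psi_{\lambda,i+1}(v-\ep_3)/\psi_{\lambda,i}(v)]_-.
\end{equation}
The right side has a pole at $z$. The term $X_i^-(v)X^+_{i,0}$ has poles only at removable boxes. So the eigenvalue $\psi_{\lambda+\square}$ occurs in degree $l+1$, and the components in both directions between it and $|\lambda\rangle$ are nonzero. By the dimension count, these eigenvalues have multiplicity one and there are no others. This completes the induction.
\end{proof}

To compute the matrix coefficients we use the following observation. It follows from the definition of the weight and the inequalities $r_i>\frac12$.

\begin{itemize}
\item[$(*)$] Among the monomials of multidegree $-\beta$ in $\Sym(L_{<0})$, the monomial $\prod_iE_{b_i,a_{i+1}}^{\beta_i}$ is the only one of maximal weight. The same holds for $\prod_iE_{b_{i+1},a_i}^{\beta_i}$ among the monomials of multidegree $\beta$ in $\Sym(L_{>0})$.
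\end{itemize}

We use $(*)$ together with the fact that $(P_0)_0$, and hence $R$, has no nonzero elements of negative weight, and only scalars in weight $0$. Let $g_\beta$ be the word $\prod_i(g^{(r_i)}_{i,i+1})^{\beta_i}$. Its symbol is the first monomial in $(*)$.

Let $y\in\mathcal B$ have multidegree $-\beta$ and degree $-l$. By \eqref{kernel}, we can write uniquely
\begin{equation}\label{expand}
y1_l=\sum_g\rho_g\,g1_l\qquad(\rho_g\in R),
\end{equation}
where $R$ acts through the $D_j$. Let $\nu(y)$ be the value of $\rho_{g_\beta}$ at $\alpha$.

\begin{Lemma}\label{w}
There is a unique $w=\sum_\beta w_\beta$ in the completion of $V_\alpha$ such that $yw_\beta=\nu(y)|\emptyset\rangle$ for all such $y$. It satisfies $X_i^+(u)w=D_i(u)^{-1}w$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{GT}, the elements $y$ separate the vectors of multidegree $\beta$. By \eqref{expand}, so do the words of multidegree $-\beta$. The number of these words is the dimension of this space. Hence they form a basis of its dual, and we define $w_\beta$ by $gw_\beta=\delta_{g,g_\beta}|\emptyset\rangle$.

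Let $c_i$ $(i\in\Z/n\Z)$ be variables with the weight and multidegree of $E_{b_i,a_{i+1}}$. Let $L^+$ act on $\C[c]/\C[c]_{<-l}$ by $E_{b_i,a_{i+1}}\mapsto c_i$, and by $\chi$ on the other root vectors. In the induced $U$-module, $1$ is a Whittaker vector.

By $(*)$, $g\cdot1=\delta_{g,g_\beta}c^\beta$ for words of multidegree $-\beta$. So $y\cdot1=\rho_{g_\beta}c^\beta$. By \eqref{Xplus}, $X_i^+(u)\cdot1=D_i(u)^{-1}c_i$. It follows that $\nu(y'X_i^+(u))=\nu(y'D_i(u)^{-1})$ for every multihomogeneous $y'\in\mathcal B$. Since these elements separate vectors, the last claim follows.
\end{proof}

Take residues in $X_i^+(u)w=D_i(u)^{-1}w$. By induction, all coordinates of $w$ are nonzero. We normalize the basis so that $w=\sum_\lambda|\lambda\rangle$. The same residues, together with \eqref{residue}, give
\begin{equation}\label{matrix}
\begin{gathered}
\langle\lambda|X_i^+(u)|\lambda+\square\rangle=\frac1{\psi'_{\lambda,i}(z)(u-z)},\qquad
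\langle\lambda+\square|X_i^-(u)|\lambda\rangle=-\frac{\psi_{\lambda,i+1}(z-\ep_3)}{u-z},\\
H_i(u)|\lambda\rangle=\frac{\psi_{\lambda,i+1}(u-\ep_3)}{\psi_{\lambda,i}(u)}|\lambda\rangle.
\end{gathered}
\end{equation}
By \eqref{euler}, the operators $X_i^+(u)$ and $X_i^-(u)$ are adjoint for the diagonal form
\begin{equation}\label{form}
(|\lambda\rangle,|\lambda\rangle)=(-1)^{\sum_ir_i\beta_i}/\eu(T_\lambda)\qquad(\lambda\vdash\beta).
\end{equation}
We identify $|\lambda\rangle$ with the class of the fixed point $\lambda$ divided by $\eu(T_\lambda)$. Then \eqref{form} is the intersection form up to sign, and $w_\beta$ is the fundamental class.

\section{A homomorphism from the shifted affine Yangian to $\mathcal U(\W)\widehat\otimes\mathcal D$}

\begin{Lemma}\label{relations}
The operators \eqref{matrix} satisfy \eqref{Y1}--\eqref{Y4}.
\end{Lemma}
\begin{proof}
The relation \eqref{Y2} follows from \eqref{phi}. The second relation of \eqref{Y1} with $i=j$ is \eqref{XX}.

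Let $\square,\square'$ be distinct addable boxes of $\lambda$, with colours $i,j$ and positions $z,z'$. The presence of $\square'$ divides the coefficient for removing $\square$ by $\varphi_{ij}(z-z')$. The presence of $\square$ multiplies the coefficient for adding $\square'$ by $\varphi_{j+1,i}(z'-z-\ep_3)=\varphi_{ij}(z-z')$. This proves \eqref{Y1} for $i\neq j$.

By adjointness, it remains to check \eqref{Y3} and \eqref{Y4} for $X^+$. If two boxes can be removed in either order, \eqref{Y3} follows from the previous paragraph and \eqref{phi}. If only one order is possible, the factor $\zeta^\pm_{ij}$ in front of it vanishes.

For \eqref{Y4}, fix a skew diagram with $m$ boxes of colour $i$ and one box of colour $j$. Let $z_1,\dots,z_m$ be the positions of the former relative to the latter, and put $z_{ab}=z_a-z_b$. To each ordering of the boxes, read from left to right in a product of operators, attach the product of the following factors:
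\begin{itemize}
\item $(z_{ab}-1)/z_{ab}$ for each pair of boxes of colour $i$ with $a$ before $b$;
\item $\zeta^-_{ij}(z_a)$ or $\zeta^+_{ij}(z_a)$, according as $a$ comes before or after the box of colour $j$.
\end{itemize}
The skew diagram contains no $2\times2$ square. So this product vanishes exactly when the boxes cannot be added in the given order. Any two admissible orders are connected by exchanges of neighbours. Hence, by the computation for \eqref{Y3}, the contribution of each order is this product times a common constant.

It follows that the matrix coefficient of \eqref{Y4} is a multiple of $F_m$, where $F_0=1$ and
\[
F_m=\sum_{a=1}^mF_{m-1}(z_b:b\neq a)\Bigl(\zeta^-_{ij}(z_a)\prod_{b\neq a}\frac{z_{ab}-1}{z_{ab}}-\zeta^+_{ij}(z_a)\prod_{b\neq a}\frac{z_{ab}+1}{z_{ab}}\Bigr).
\]
For $n\geq3$, the $\zeta^\pm_{ij}$ are monic and linear with $\zeta^-_{ij}-\zeta^+_{ij}=1$. So $F_1=1$ and $F_2=0$.

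For $n=2$, we have $\zeta^\pm_{ij}=z^2\mp z+c$ with $c=\ep_2\ep_3$. So $F_1=2z_1$ and $F_2=4(z_1z_2+c)$. Put $\phi_1=(z_2z_3+c)(z_1^2+c)$, and define $\phi_2,\phi_3$ cyclically. Then
\[
\tfrac18F_3=\sum_a(z_1z_2z_3+cz_a)\Bigl(1+\prod_{b\neq a}z_{ab}^{-1}\Bigr)-\sum_{a<b}\frac{\phi_a-\phi_b}{z_{ab}}.
\]
Both sums equal $3z_1z_2z_3+c(z_1+z_2+z_3)$. Hence $F_3=0$.
\end{proof}

\begin{Lemma}\label{faithful}
Let $k\notin\mathbb Q$. If a homogeneous $y\in\mathcal Y$ kills $V_\alpha$ for all generic $\alpha$, then $y1_l=0$ for all $l$.
\end{Lemma}
\begin{proof}
We use induction on $l$. By \eqref{kernel} and Theorem~\ref{generation}, we can write $y1_l=\sum_gy_g\,g1_l$, where $y_g\in\mathcal Y$ and $\deg g=-l$. So $y$ acts on $(V_\alpha)_l$ as $\sum_gy_gg$. The words $g$ form a basis of the dual of $(V_\alpha)_l$, by the proof of Lemma~\ref{w}. Hence $y_g|\emptyset\rangle=0$. Since $\Wh(P_0)$ is free over $R$ and the generic $\alpha$ are Zariski dense, $y_g1_0=0$. Therefore $y1_l=0$.
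\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
(1) Let $y\in\mathcal Y$ be the difference of the two sides of a defining relation of $\Ymu$. By Lemmas~\ref{relations} and~\ref{faithful}, $y1_l=0$ for $k\notin\mathbb Q$. By the definition of the currents, the coordinates of $y1_l$ in the PBW basis of $P_l$ are polynomials in $k$. So $y1_l=0$ for every $k$.

Thus $\Ymu$ acts on all Whittaker vectors, and $\Psi$ induces the homomorphism $\Phi$. The highest weights are given by \eqref{V}. Theorem~\ref{B} now follows from \eqref{DH}, Lemma~\ref{GT}, \eqref{matrix} and \eqref{form}.

(2) Suppose that $\ep_3\neq0$. Let $a\in\mathcal A$ be homogeneous and $l\geq0$. By Theorems~\ref{morita} and~\ref{generation} and by \eqref{DH}, there is $y\in\Ymu$ with $a\theta(1_l)=\Phi(y)\theta(1_l)$. By \eqref{free}, every degree $0$ vector of a module $K\otimes\F$ with $K_{<-l}=0$ is the image of $\theta(1_l)$ under a map $\mathsf H(P_l)\to K$. So $a-\Phi(y)$ kills all these vectors, that is, $a-\Phi(y)\in\overline{\mathcal A\mathcal A_{<-l}}$. Hence the image is dense.

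Suppose that $\ep_3=0$. By the defining relations, a degree $0$ element of $\Ymu$ acts on the highest weight vector by a polynomial in the coefficients of the $p_{i+1}/p_i$. For $p_i=(u-c)u^{r_i-1}$, this is independent of $c$. The action of $\Psi(D_i(u))$ does depend on $c$. So the image is not dense.

(3) follows from Lemma~\ref{faithful}.

(4) Choose $\alpha$ such that each $p_{i+1}(u-\ep_3)/p_i(u)$ has $r_i$ distinct poles. On the highest weight vector, the matrix $(H_{i,s+s'})_{s,s'\geq0}$ then has rank $r_i$. By \eqref{Y1}, the $X^-_{i,s}$ would produce at least $\sum_ir_i$ independent vectors of degree $1$. But $\dim(\M_\alpha)_1=\sum_i\min(r_i,r_{i+1})$. This is smaller unless all $r_i$ are equal.
\end{proof}

\section{The AGT relation with a surface operator}

The modes
\[
\mathsf e_i=W(E_{b_i,a_{i+1}}),\qquad\mathsf f_i=W(E_{b_{i+1},a_i})\qquad(i\in\Z/n\Z)
\]
come from the generators of highest conformal weight in the multidegrees $-\mathbf 1_i$ and $\mathbf 1_i$.

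\begin{Definition}
A \emph{coherent vector} is an element $\mathsf w=\sum_\beta\mathsf w_\beta$ of the completion of $\M_\alpha$ such that $\mathsf w_0$ is the highest weight vector, $\mathsf e_i\mathsf w=\mathsf w$ for all $i$, and all other modes $W(x)$ of negative degree kill $\mathsf w$.

A \emph{coherent covector} is a functional $\mathsf w^*$ on $\M_\alpha$ such that $\mathsf w^*(\mathsf w_0)=1$, $\mathsf w^*\mathsf f_i=\mathsf w^*$ for all $i$, and $\mathsf w^*W(x)=0$ for all other modes of positive degree.
\end{Definition}

\begin{proof}[Proof of Theorem~\ref{Cth}]
By Theorem~\ref{B}, $\M_\alpha$ is irreducible. This gives the uniqueness statements. The map $\theta_0$ induces a map $V_\alpha\to\M_\alpha$, which we denote by the same letter.

First we show that $\mathsf w=\theta_0(w)$ is coherent. Let $\mathsf m$ be a product of modes of negative degree, with multidegree $-\beta$ and degree $-l$. By Lemma~\ref{gr}, $\theta_0$ is a filtered isomorphism in the lowest degree of $P_l$. So we can write
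\[
\mathsf m\,\theta_0(1_l)=\theta_0\Bigl(\sum_g\rho_g\,g1_l\Bigr)\qquad(\rho_g\in R).
\]
By $(*)$, $\rho_{g_\beta}=1$ if every factor of $\mathsf m$ is some $\mathsf e_i$, and $\rho_{g_\beta}=0$ otherwise. By naturality, $\mathsf m\,\mathsf w_\beta=\rho_{g_\beta}\mathsf w_0$. The products $\mathsf m$ separate the vectors of the irreducible module $\M_\alpha$. Hence $\mathsf w$ is coherent.

Next, the ordered monomials in the modes of positive degree give a basis of $\mathcal P_0$ over $R$. In multidegree $\beta$, let $\mathsf w^*$ be the coefficient of $\prod_i\mathsf f_i^{\beta_i}$, evaluated at $\alpha$. Apply any product of modes of positive degree to $\mathsf w_0$. By $(*)$, the value of $\mathsf w^*$ on the result is $1$ if every factor is some $\mathsf f_i$, and $0$ otherwise. So $\mathsf w^*$ is coherent.

Finally, we compare $\mathsf w^*$ with the form \eqref{form}. For a word $g$ of multidegree $-\beta$, the proof of Theorem~\ref{generation} gives a unique $\eta_g\in\Wh(P_0)$ with $\pi(\eta_g)=\pi(\tau(g)1_0)$. Its weight is that of $\tau(g)$. For $g=g_\beta$, its symbol is $\prod_iE_{b_{i+1},a_i}^{\beta_i}$. By $(*)$, we obtain $\mathsf w^*(\theta_0(\eta_g))=\delta_{g,g_\beta}$.

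Let $y\in\mathcal B$ be as in \eqref{expand}. Lemma~\ref{transpose} and the injectivity of $\pi$ give $\tau(y)1_0=\sum_g\eta_g\rho_g$. Therefore
\[
\mathsf w^*\bigl(\theta_0(\tau(y)|\emptyset\rangle)\bigr)=\nu(y)=(yw_\beta,|\emptyset\rangle)=(w_\beta,\tau(y)|\emptyset\rangle).
\]
The vectors $\tau(y)|\emptyset\rangle$ span $V_\alpha$, so $\mathsf w^*\circ\theta_0=(w,\ \cdot\ )$. By \eqref{form}, we conclude that
\[
\mathsf w^*(\mathsf w_\beta)=(w_\beta,w_\beta)=(-1)^{\sum_ir_i\beta_i}\sum_{\lambda\vdash\beta}\frac1{\eu(T_\lambda)}.\qedhere
\]
\end{proof}

\end{document}
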